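\documentclass[reqno,12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,a4wide}
\usepackage[colorlinks=true]{hyperref}

\newtheorem{theo}{Theorem}[section]
\newtheorem{prop}[theo]{Proposition}
\newtheorem{defi}[theo]{Definition}
\newtheorem{lemm}[theo]{Lemma}
\newtheorem{corr}[theo]{Corollary}
\newtheorem{rem}[theo]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\eps}{\varepsilon}
\newcommand{\cO}{\mathcal O}
\newcommand{\bH}{\mathbf H}
\newcommand{\bT}{\mathbf T}
\newcommand{\bV}{\mathbf V}
\newcommand{\ket}[1]{|#1\rangle}
\DeclareMathOperator{\ad}{ad}

\title[Exponentially precise simulation for Coulomb Hamiltonians]{Exponentially precise quantum simulation and full-order Trotter splittings for Coulomb Hamiltonians}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that the Schr\"odinger evolution of $N$ particles in $\R^3$ with unregularized Coulomb interaction can be simulated for time $t$ and to $L^2$-error $\eps$ by a quantum circuit with
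$$(N^2+N^4t)\,\log^{\cO(1)}\big(N(1+t)/\eps\big)$$
gates. The initial state only needs a moment of some positive order in position and in momentum, and the size of these moments enters logarithmically. Earlier bounds grow like a power of $1/\eps$. In a plane-wave basis the approximation holds in operator norm, and its cost is polylogarithmic in the number of basis functions, where the best previous dependence was a cube root. The proof conjugates the Hamiltonian, by an explicit unitary, to the kinetic energy plus an interaction of norm $N^3$ up to logarithms. After this conjugation, Trotter splittings of every order converge in operator norm at their classical rate.
\end{abstract}
\subjclass[2020]{35Q40, 68Q12, 81Q05}
\keywords{Trotter splitting, Coulomb singularity, quantum simulation, normal form}

\maketitle
\tableofcontents

\section{Introduction}

We study the cost of computing the propagator $e^{-it\bH}$ of the molecular Hamiltonian
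\begin{equation}\label{eq:H}
\bH=\bT+\bV=-\sum_{j=1}^{N_0}\frac{\Delta_{x_j}}{2m_j}+\sum_{i=1}^{N_0}\sum_{j=i+1}^{N}\frac{z_iz_j}{|x_i-x_j|}
\end{equation}
on $L^2(\R^{3N_0})$, with domain $H^2(\R^{3N_0})$. There are $N$ point charges. The first $N_0$ of them move, and the others, if any, are clamped at positions $x_j=R_j$. The standard method is the Trotter splitting $(e^{-it\bV/n}e^{-it\bT/n})^n$, which also underlies early quantum algorithms for chemical dynamics \cite{K+08}.

For bounded Hamiltonians, high precision is cheap. A splitting of order $r$ has error $\cO(n^{-r})$ in operator norm, and a quantum computer can reach error $\eps$ at a cost logarithmic in $1/\eps$ \cite{B+15}. Neither statement has been available for \eqref{eq:H}. Becker, Galke, van Luijk and Salzmann \cite{BGLS24}, motivated by run-time guarantees, proved every rate below $1/4$ for the Trotter splitting of molecular Hamiltonians on $H^2$. They also pointed out that the commutators of $\bT$ and $\bV$ are too singular for higher-order schemes to be expected to help.

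One can instead discretize first, with a momentum cutoff $K$, and apply an algorithm for matrices. The cusps of the wave function then force $K$ to grow like a power of $1/\eps$. Already the ground state of hydrogen needs $K\gtrsim\eps^{-2/5}$. The norm of the discretized potential grows linearly in $K$, and the cost of all algorithms known to us grows at least as fast. Both routes lead to the same question:
\begin{center}
\emph{Does the Coulomb singularity force the cost of simulating a molecule\\ to grow like a power of $1/\eps$?}
\end{center}

We show that it does not. Suppose that, up to an $L^2$-error $\eps$, the state $\psi$ and its Fourier transform are supported in a ball of radius $\rho$, and that $|R_j|\le\rho$. Then a quantum circuit with
\begin{equation}\label{eq:intro1}
(N^2+N^4t)\,\log^{\cO(1)}\big(N\rho(1+t)/\eps\big)
\end{equation}
gates maps $\psi$ to $e^{-it\bH}\psi$ up to an $L^2$-error $\cO(\eps)$ (Theorem~\ref{thm:continuum}). All discretization errors are included, and the potential is not smoothed. For a state with finite kinetic energy and finite spatial variance one can take $\rho=\cO(1/\eps)$, so the cost is polylogarithmic in $1/\eps$.

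This follows from a result on the usual plane-wave discretization $H=T+V$ with $\mathcal N$ basis functions per particle. We approximate $e^{-itH}$ in operator norm with
\begin{equation}\label{eq:intro2}
(N^2+N^4t)\,\log^{\cO(1)}\big(N\mathcal N(1+t)/\eps\big)
\end{equation}
gates (Theorem~\ref{thm:planewave}). An exponentially large basis is thus affordable, although both $\|T\|$ and $\|V\|$ are then exponentially large.

The source of both bounds is a normal form (Theorem~\ref{thm:normal}). We construct a unitary $U$ and a Hermitian matrix $B$, both efficiently accessible to a quantum computer, such that $H=U(T+B)U^*$ up to an error $\delta$ and $\|B\|\le\lambda$, where $\lambda\sim N^3\log^6(N\mathcal N/\delta)$. The construction also controls any fixed number of commutators of $B$ with $T$. If $S(\tau)$ is a splitting of order $r$ for $T+B$, then
\begin{equation}\label{eq:intro3}
\big\|U S(t/n)^nU^*-e^{-itH}\big\|\lesssim\frac{(\lambda t)^{r+1}}{n^r}+t\delta
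\end{equation}
(Corollary~\ref{cor:trotter}). One correction at each end of the Trotter product, together with the replacement of $V$ by $B$, therefore restores the full order.

\subsection{Techniques}
The construction depends on an energy scale $\eta$, which will be $N^2$ up to logarithms.

\emph{Step 1: Energy shells.}
The moduli of the entries in a column of a pair interaction add up to about $K$. If we keep only the entries that change the kinetic energy by an amount in a given interval of length $\eta$, the sum drops to $\cO(\sqrt\eta\log\mathcal N)$. This holds wherever the interval lies and however fast the particles move. Lemma~\ref{lem:shell} proves a constructive version, in which each shell is an average of explicit matrices with at most one entry in each row and column.

\smallskip
\emph{Step 2: Time-averaged commutators.}
Integrating $e^{isT}Ve^{-isT}$ against $e^{\eta s}$ over $s<0$ divides the $h$-th shell by about $\eta|h|$. The sum over the shells then costs only another logarithm. In an iterated commutator, each new pair must share a particle with the previous ones, which leaves about $N$ choices instead of $N^2$. Each factor $V$ therefore contributes $N/\sqrt\eta$ up to logarithms (Proposition~\ref{prop:key}).

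\smallskip
\emph{Step 3: The normal form.}
We switch the interaction on during a time of order $1/\eta$. The resulting propagator conjugates $H$ to $T$ plus a series of the commutators from Step 2, which we truncate at logarithmic order. The same series generates the conjugation as a function of the coupling constant. It is thus the only object that has to be turned into a circuit.

\smallskip
Since the basis size enters \eqref{eq:intro2} only through its logarithm, a crude estimate of the discretization error suffices for \eqref{eq:intro1}.

\subsection{Related works}
The rate $n^{-1/4}$ for the splitting into $\bT$ and $\bV$ was obtained for the hydrogen ground state in \cite{B+24}. After \cite{BGLS24}, Fang, Wu and Soffer \cite{FWS25} proved it for all $H^2$ data with a constant $\cO(N^{4.5})$. Fang and Wu \cite{FW26} extended this to the Strang splitting, found better rates under symmetry assumptions, and showed that the one-step error of both schemes is of exact order $5/4$. We make no claim about the rate of the unmodified splitting.

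For the plane-wave Hamiltonian, Babbush, Berry, McClean and Neven \cite{BBMN19} used the interaction picture algorithm of Low and Wiebe \cite{LW18} to obtain $N^3Kt$ gates up to logarithms, see also \cite{S+21}. At fixed density this is $N^{8/3}\mathcal N^{1/3}t$. It is the closest earlier result and, to our knowledge, had the best dependence on $\mathcal N$. Later algorithms improve the dependence on $N$ but remain polynomial in $\mathcal N$ \cite{B+25,D+26}. Berry, Tikku, Simon and Babbush \cite{BTSB26} bound the basis-set error in a fixed periodic cell by $\cO(K^{-5/2})$ for evolved states in the domain of the squared Hamiltonian, and by $\cO(K^{-3})$ for ground energies. They also report concurrent bounds by Fang and Zhang. Combined with \cite{BBMN19}, their estimates give costs of order $\eps^{-2/5}$ for dynamics and $\eps^{-4/3}$ for energies. We obtain $\log^{\cO(1)}(1/\eps)$ and $\eps^{-1}\log^{\cO(1)}(1/\eps)$. Polylogarithmic dependence on $\eps$ in the continuum was known for bounded potentials and very regular solutions \cite{C+22}. Our bounds are asymptotic. On coarse grids, $K\lesssim N$, the earlier algorithms are cheaper, and we have not optimized the powers of the logarithm.

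Several ingredients are borrowed. Step 1 is a lattice counterpart of Kato smoothing \cite{K66}. Decompositions into $1$-sparse matrices are standard in Hamiltonian simulation \cite{BACS07}, sampling from dyadic boxes is used in \cite{BBMN19}, and Dyson integrals are evaluated path by path in \cite{KH21}. The identity behind Step 3 is due to Gell-Mann and Low \cite{GL51}. Suppressing large energy transfers by a conjugation is the idea of the similarity renormalization group \cite{GW93,W94}, and truncated linked-cluster normal forms appear in the theory of prethermalization \cite{ADHH17}. In numerical analysis, conjugating a splitting method is called processing \cite{BCM24}. What is new here is the constructive shell decomposition of the Coulomb interaction, and the resulting normal form, whose size and cost are polylogarithmic in the cutoff.

\subsection{Outline of the article}
\begin{itemize}
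\item[-] In Section~\ref{sec:sparse}, we decompose the Coulomb interaction into energy shells and bound its time-averaged commutators.
\item[-] In Section~\ref{sec:normal}, we construct the normal form and prove \eqref{eq:intro3}.
\item[-] In Section~\ref{sec:circuits}, we turn the normal form into a circuit and prove \eqref{eq:intro2}.
\item[-] In Section~\ref{sec:continuum}, we pass to the continuum, prove \eqref{eq:intro1}, and give applications to Trotter convergence and to bound-state energies.
\end{itemize}

\smallskip\noindent\textbf{Notation.}
We assume $N\ge2$, $1\le N_0\le N$, $|z_j|\le\zeta$ and $1\le m_j\le\zeta$ for a fixed integer $\zeta$. The $R_j$ may coincide, so a clamped nucleus of large charge can be counted as several unit charges. Constants $C$, and those implied by $\lesssim$ and $\cO$, depend only on $\zeta$ and on the splitting scheme and its order $r$, unless we say otherwise. We write $\ad_TA=[T,A]$, and $[u]=\max\{1,|u|_\infty\}$ for $u\in\Z^D$. All results hold on the full tensor product and are unaffected by spin. In particular, they apply to fermions and to bosons.

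\section{Sparse representations of the Coulomb interaction}\label{sec:sparse}

\subsection{The plane-wave Hamiltonian}
Fix a box length $L\ge1$ and an integer $b\ge1$. Put
\[
\kappa=2\pi/L,\qquad K=\kappa2^{b-1},\qquad \mathcal N=2^{3b},\qquad G=\{-2^{b-1},\dots,2^{b-1}-1\}^{3N_0}.
\]
The space $\ell^2(G)$ consists of $3N_0b$ qubits and has the basis $\ket p$, where $p=(p_1,\dots,p_{N_0})\in G$ and $p_j\in\Z^3$. By a \emph{pair} we mean a set $a=\{i,j\}$ with $i<j\le N$ and $i\le N_0$. For $\nu\in\Z^3$, let $p+\nu^a$ be obtained from $p$ by adding $\nu$ to $p_i$ and, if $j\le N_0$, subtracting $\nu$ from $p_j$. The Galerkin projection of the periodic Coulomb Hamiltonian is $H=T+V$, where $V=\sum_aV_a$ and
\begin{equation}\label{eq:TV}
\begin{split}
T\ket p&=T(p)\ket p,\qquad T(p)=\sum_{j\le N_0}\frac{\kappa^2|p_j|^2}{2m_j},\\
V_a\ket p&=\frac{z_iz_j\kappa}{2\pi^2}\sum_{\nu\ne0,\ p+\nu^a\in G}\frac{e^{-2\pi i\nu\cdot\bar R_j}}{|\nu|^2}\ket{p+\nu^a}.
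\end{split}
\end{equation}
Here $\bar R_j=R_j/L \bmod \Z^3$ if $j$ is clamped, and $\bar R_j=0$ otherwise.

All logarithmic factors will be expressed through one integer
\[
q\ge b+\log_2N.
\]
Note that $\|T\|\lesssim N4^b\le4^q$. We call a quantity \emph{negligible} if its norm is at most $(qN2^b)^C2^{-q}$. Rounding the parameters $\kappa$, $1/m_j$, $z_j$ and $\bar R_j$ in \eqref{eq:TV} to $q$ binary places changes $T$ and $V$ by negligible amounts, and Theorem~\ref{thm:normal} below allows for such errors. Until the end of its proof we therefore assume that the parameters have this form, with $0<\kappa\le8$. Kinetic energies can then be compared exactly. We also fix an integer $\eta\ge1$ with $\cO(q)$ digits, to be chosen in \eqref{eq:eta}.

\subsection{Sparse representations}
We need a norm bound that also describes a circuit. Call a matrix $X$ on $\ell^2(G)$ \emph{elementary} if there is an injection $\varphi$ from a subset of $G$ into $G$ such that
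\[
X\ket p=x(p)\ket{\varphi(p)},\qquad |x(p)|\le1,
\]
on that subset and $X\ket p=0$ elsewhere. Elementary matrices are contractions, and their products are elementary.

\begin{defi}[Sparse representation]
A matrix $A$ has a sparse representation of weight $\alpha$ if
\[
A=\alpha\,\mathbb E_yX_y,
\]
where $y$ is a uniformly random string of $q^{\cO(1)}$ bits, each $X_y$ is elementary, and the following holds. Given $(y,p)$, a Boolean circuit of size $Nq^{\cO(1)}$ computes $\varphi_y(p)$ and $\varphi_y^{-1}(p)$, or reports that they are undefined, and computes $x_y(p)$ to any prescribed number $\cO(q)$ of digits.
\end{defi}

Clearly $\|A\|\le\alpha$, and the weight can always be increased. When $A$ depends on an index, we require one circuit that takes the index as a further input.

We build representations by the following \emph{summation rule}. Let $A=\sum_uA_u$, where $A_u$ has a representation of weight $\alpha_u$. Suppose that $u$ can be drawn with probability $\mathbb P(u)\ge\alpha_u/\alpha$, where the drawing is allowed to fail, and that drawing $u$ and computing $\mathbb P(u)$ and $\alpha_u$ take $q^{\cO(1)}$ bit operations. Then $A$ has a representation of weight $\alpha$. Indeed, draw $u$, draw $X$ from the representation of $A_u$, and return $\alpha_uX/(\alpha\mathbb P(u))$. On failure, return $0$.

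We use two ways of drawing. First, each element of $\{1,\dots,M\}$ can be drawn with probability $2^{-\lceil\log_2M\rceil}\ge1/(2M)$. Second, each $u\in\Z^D$ with $|u|_\infty<2^c$ can be drawn with probability
\begin{equation}\label{eq:draw}
\mathbb P(u)\ge\frac1{2c\,4^D[u]^D}.
\end{equation}
To do so, draw $j\in\{0,\dots,c-1\}$, draw $u$ uniformly from $\Z^D\cap[-2^{j+1},2^{j+1})^D$, and fail unless $2^j\le[u]<2^{j+1}$.

\subsection{Energy shells}
For $h\in\Z$, let $V_a^h$ be the matrix that keeps the entries $\langle p'|V_a\ket p$ with
\begin{equation}\label{eq:shell}
(h-\tfrac12)\eta\le T(p')-T(p)<(h+\tfrac12)\eta
\end{equation}
and is zero elsewhere. Then $V_a=\sum_hV_a^h$, and only $|h|\le\|T\|+1$ contribute.

\begin{lemm}[Shell decomposition]\label{lem:shell}
The matrices $V_a^h$ have sparse representations of a common weight $w\lesssim q\sqrt\eta$, in which $p'=\varphi_y(p)$ satisfies \eqref{eq:shell} whenever it is defined.
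\end{lemm}

\begin{proof}
Let $a=\{i,j\}$. Define the reduced mass and the relative momentum by
\[
\frac1\mu=\frac1{m_i}+\frac1{m_j},\qquad P=\mu\Big(\frac{p_i}{m_i}-\frac{p_j}{m_j}\Big)\in\R^3,
\]
omitting the terms with index $j$ if $j$ is clamped. Then $\mu\le\zeta$. The point $p'=p+\nu^a$ has relative momentum $P'=P+\nu$, and
\begin{equation}\label{eq:transfer}
T(p')-T(p)=\frac{\kappa^2}{2\mu}\big(|P'|^2-|P|^2\big).
\end{equation}
Write $\nu=(\nu_1,\nu_\perp)$ with $\nu_\perp\in\Z^2$, and let $d=\lceil\sqrt{2\zeta\eta}/\kappa\rceil$. We give the entry $(p',p)$ of $V_a^h$ the colour
\[
u=\big(\nu_\perp,\ \operatorname{sgn}P_1,\ \operatorname{sgn}P_1',\ \nu_1\bmod d\big),\qquad\text{with }\operatorname{sgn}0=1.
\]

No colour occurs twice in a column. Indeed, two distinct entries of the same colour in column $p$ have the same $P$ and the same $P'_\perp$. Their values $x,\tilde x$ of $P_1'$ have the same sign and satisfy $|x-\tilde x|\ge d$. Hence
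\[
|x^2-\tilde x^2|=|x-\tilde x|\,(|x|+|\tilde x|)\ge d^2.
\]
By \eqref{eq:transfer}, their energy transfers differ by at least $\kappa^2d^2/(2\mu)\ge\eta$, which contradicts \eqref{eq:shell}. Exchanging $P$ and $P'$ shows that no colour occurs twice in a row.

Since $|\nu|\ge[\nu_\perp]$, the entries of colour $u$ form $\zeta^2\kappa[\nu_\perp]^{-2}$ times an elementary matrix. We have $|\nu_\perp|_\infty<2^b$. By \eqref{eq:draw} with $D=2$, the colour can thus be drawn with probability at least $(256\,bd\,[\nu_\perp]^2)^{-1}$. The summation rule gives the weight
\[
w=256\,\zeta^2b\,\kappa d\le256\,\zeta^2b\,\big(8+\sqrt{2\zeta\eta}\big)\lesssim q\sqrt\eta .
\]

It remains to check the size of the circuit. Reading and writing $p_i,p_j$ and looking up the parameters of the two particles takes $Nq^{\cO(1)}$ operations. Given $p$ and $u$, the transfer \eqref{eq:transfer} is monotone in $\nu_1$ on the half-line where $P_1+\nu_1$ has the prescribed sign. Bisection within the prescribed residue class therefore finds the admissible $\nu_1$, if there is one, using exact arithmetic on rationals with $\cO(q)$ digits. The same applies if $p'$ is given. The value of the entry is explicit in \eqref{eq:TV}.
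\end{proof}

\subsection{Time-averaged commutators}
Write $V(s)=e^{isT}Ve^{-isT}$, and likewise for $V_a$ and $V_a^h$. Fix an integer $r\ge0$. A \emph{multi-index of length $k$} is an element $\gamma\in\{1,\dots,r+1\}^k$, and we put $|\gamma|=\gamma_1+\dots+\gamma_k$. For $k\ge1$ define
\begin{equation}\label{eq:I}
I_\gamma=\int_{s_1<\dots<s_k<0}e^{\eta\,\gamma\cdot s}\,\big[V(s_1),\big[V(s_2),\dots,[V(s_{k-1}),V(s_k)]\dots\big]\big]\,ds,
\end{equation}
where the bracket means $V(s_1)$ if $k=1$. The trivial estimate $\|I_\gamma\|\le(2\|V\|/\eta)^k/k!$ depends polynomially on the cutoff. The next proposition removes this dependence.

\begin{prop}[Averaged commutator bound]\label{prop:key}
There is a constant $C_0$ such that, for every multi-index $\gamma$ of length $1\le k\le q+1$, the matrix $I_\gamma$ has a sparse representation of weight
\[
N\Big(\frac{C_0Nq^3}{\sqrt\eta}\Big)^k.
\]
\end{prop}

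\begin{proof}
We expand \eqref{eq:I} in three ways, and record how to draw each new index.

First, insert $V(s_j)=\sum_{a_j}V_{a_j}(s_j)$. Since $T$ is a sum of one-particle operators, $V_a(s)$ acts only on the particles in $a$. The commutator therefore vanishes unless $a_j$ meets $a_{j+1}\cup\dots\cup a_k$ for every $j<k$. For such a sequence, these unions have at most $k$ elements. Draw $a_k$ by drawing two particles. For $j=k-1,\dots,1$, draw $a_j$ by drawing one particle from the union and one from $\{1,\dots,N\}$. We fail whenever the result is not a pair. Each relevant sequence is obtained with an explicit probability of at least $N^{-1}(4kN)^{-k}$.

Second, expand the commutator into $2^{k-1}$ signed products, and draw one of them uniformly.

Third, insert $V_{a_j}=\sum_{h_j}V_{a_j}^{h_j}$. We label the terms by the partial sums
\[
M_j=h_1+\dots+h_j,\qquad 1\le j\le k,
\]
which determine the $h_j$. Only $|M_j|\le k(\|T\|+1)<2^{Cq}$ contribute. By \eqref{eq:draw} with $D=1$, we can draw $(M_1,\dots,M_k)$ with probability at least $\prod_j(Cq[M_j])^{-1}$.

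Now fix the pairs, the order of the factors, and the shells. By Lemma~\ref{lem:shell}, we have $V_{a_j}^{h_j}=w\,\mathbb EX_j$ with independent random elementary matrices $X_1,\dots,X_k$. Let $X$ be their product in the chosen order. Applied to $\ket p$, this product gives zero or follows a single path in $G$. Let $\omega_j$ be the change of kinetic energy along that path caused by the factor $X_j$. Then $|\omega_j-\eta h_j|\le\eta/2$. Replacing each $X_j$ by $e^{is_jT}X_je^{-is_jT}$ leaves the path unchanged and multiplies $X\ket p$ by $e^{i\omega\cdot s}$. The time integral thus multiplies $X\ket p$ by
\begin{equation}\label{eq:denominators}
\int_{s_1<\dots<s_k<0}e^{(\eta\gamma+i\omega)\cdot s}\,ds=\prod_{j=1}^k\frac1{\eta(\gamma_1+\dots+\gamma_j)+i(\omega_1+\dots+\omega_j)}.
\end{equation}
The modulus of the $j$-th denominator is at least
\[
\eta\max\{j,\ |M_j|-j/2\}\ge\eta[M_j]/2 .
\]
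The integrated product is therefore $\prod_j2/(\eta[M_j])$ times an elementary matrix. Its path can be followed forwards and backwards by $k$ uses of the circuit from Lemma~\ref{lem:shell}, and its entry is then given by \eqref{eq:denominators}. Hence the fixed term has a sparse representation of weight $w^k\prod_j2/(\eta[M_j])$.

When we divide this weight by the probability of the term, the factors $[M_j]$ cancel. The summation rule gives $I_\gamma$ the weight
\[
N(4kN)^k\cdot2^{k}\cdot(Cq)^k\cdot\Big(\frac{2w}\eta\Big)^k\le N\Big(\frac{C_0Nq^3}{\sqrt\eta}\Big)^k.\qedhere
\]
\end{proof}

\section{A bounded normal form and its Trotter splitting}\label{sec:normal}

From now on we take
\begin{equation}\label{eq:eta}
\eta=C_1N^2q^6,\qquad\lambda=N\eta,
\end{equation}
with an integer $C_1$ so large that $\beta:=C_0/\sqrt{C_1}\le16^{-(r+1)}$. The weight in Proposition~\ref{prop:key} is then $N\beta^k$. The gate counts \eqref{eq:intro1} and \eqref{eq:intro2} use only $r=0$. Larger $r$ is needed for the Trotter splitting.

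\subsection{Switching on the interaction}
Let
\[
f(g)=1-(1-g)^{r+1}=\sum_{j=1}^{r+1}f_jg^j .
\]
Then $f(0)=0$, $f(1)=1$, and $f'$ has a zero of order $r$ at $g=1$. For a multi-index of length $k$, put $f_\gamma=f_{\gamma_1}\cdots f_{\gamma_k}$, so that $|f_\gamma|\le2^{(r+1)k}$.

For real $g$, set $F_g(s)=f(ge^{\eta s})$ and let $W_g(s)$ be the unitary solution of
\[
i\partial_sW_g(s)=F_g(s)V(s)W_g(s),\qquad W_g(-\infty)=I.
\]
It exists and is unique because $V$ is a matrix and $F_g$ is integrable at $-\infty$. With $W_g=W_g(0)$, define
\[
\mathcal B(g)=W_g^*\big(T+f(g)V\big)W_g-T,\qquad\mathcal Q(g)=W_g^*VW_g.
\]
Thus $H=W_1(T+\mathcal B(1))W_1^*$. We use the commuting operations $\vartheta=g\,\partial_g$ and $\mathcal D=\frac i\eta\ad_T$.

\begin{lemm}\label{lem:series}
We have $\mathcal B(g)=\sum_{l\ge1}g^lB_l$ and $\mathcal Q(g)=\sum_{l\ge0}g^lQ_l$ with Hermitian coefficients and $Q_0=V$. Moreover,
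\begin{equation}\label{eq:flow}
\vartheta\mathcal Q=\frac i\eta[\mathcal B,\mathcal Q],\qquad(\vartheta+\mathcal D)\mathcal B=gf'(g)\,\mathcal Q.
\end{equation}
For $l\le q$, the matrix $B_l$ has a sparse representation of weight $2^{-l}\lambda$, and
\begin{equation}\label{eq:Ql}
\|Q_l\|\le2^{-l}N\big((q+1)\eta+2\|T\|\big).
\end{equation}
\end{lemm}

\begin{proof}
By uniqueness, $W_{ge^{\eta\sigma}}(s)=e^{-i\sigma T}W_g(s+\sigma)e^{i\sigma T}$ for real $\sigma$. Differentiating in $\sigma$ at $\sigma=s=0$ gives the Gell-Mann--Low identity
\begin{equation}\label{eq:GL}
i\eta\,\vartheta W_g=\big(T+f(g)V\big)W_g-W_gT=W_g\mathcal B(g).
\end{equation}
Applying $\vartheta$ to the definitions of $\mathcal Q$ and $\mathcal B$ and using \eqref{eq:GL} yields \eqref{eq:flow}.

Since $V'(s)=i[T,V(s)]$, we have
\[
\partial_s\Big(W_g(s)^*\big(T+F_g(s)V(s)\big)W_g(s)\Big)=F_g'(s)\,W_g(s)^*V(s)W_g(s).
\]
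Hence $\mathcal B(g)$ is the integral of the right-hand side over $s<0$. For any fixed matrix $A$,
\[
W_g(s)^*AW_g(s)=A+i\int_{-\infty}^sF_g(s')\,W_g(s')^*[V(s'),A]W_g(s')\,ds'.
\]
We iterate this identity and expand $F_g$ and $F_g'$ in powers of $g$. The resulting series converge absolutely for all $g$, because the ordered time integrals contribute a factor $1/k!$. Writing $k$ for the length of $\gamma$, we obtain
\begin{equation}\label{eq:coefficients}
B_l=\eta\sum_{|\gamma|=l}i^{k-1}\gamma_kf_\gamma I_\gamma,\qquad Q_l=\sum_{|\gamma|=l}i^kf_\gamma\tilde I_\gamma,
\end{equation}
where
\[
\tilde I_\gamma=\int_{s_1<\dots<s_k<0}e^{\eta\,\gamma\cdot s}\,\big[V(s_1),\dots,[V(s_k),V]\dots\big]\,ds.
\]
For $l=0$ the multi-index is empty, $f_\gamma=1$ and $\tilde I_\gamma=V$. The coefficients are Hermitian because $\mathcal B(g)$ and $\mathcal Q(g)$ are Hermitian for real $g$.

Let $1\le l\le q$. A multi-index with $|\gamma|=l$ is a composition of $l$, so it can be drawn with probability $2^{1-l}$. Its length satisfies $k\le l\le(r+1)k$, and hence
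\begin{equation}\label{eq:small}
2^{l}(r+1)|f_\gamma|\,\beta^k\le2^{-l}(r+1)\,8^{(r+1)k}\beta^k\le2^{-l}.
\end{equation}
Proposition~\ref{prop:key} and the summation rule now give $B_l$ the weight $2^{-l}N\eta$.

Finally, shifting all times by the last one in \eqref{eq:I} shows that
\[
I_{(\gamma,1)}=\int_{-\infty}^0e^{(l+1)\eta s}e^{isT}\tilde I_\gamma e^{-isT}\,ds,\qquad\text{so}\qquad\tilde I_\gamma=\big((l+1)\eta+i\ad_T\big)I_{(\gamma,1)} .
\]
This includes the case $l=0$. Since $\|I_{(\gamma,1)}\|\le N\beta^{k+1}$, the bound \eqref{eq:Ql} follows from \eqref{eq:coefficients} and \eqref{eq:small}.
\end{proof}

\subsection{The normal form}
Lemma~\ref{lem:series} controls only the first $q$ coefficients, and we do not estimate the rest. Instead, we truncate $\mathcal B$ and use \eqref{eq:GL} to define a new unitary. Put
\begin{equation}\label{eq:U}
B(g)=\sum_{l=1}^qg^lB_l,\qquad i\eta\,U'(g)=U(g)\sum_{l=1}^qg^{l-1}B_l,\quad U(0)=I.
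\end{equation}

\begin{theo}[Bounded normal form]\label{thm:normal}
Let $r\ge0$ and $q\ge b+\log_2N$, and let $\eta=C_1N^2q^6$ and $\lambda=N\eta$ be as in \eqref{eq:eta}. The matrix $U=U(1)$ is unitary. The matrix $B=B(1)$ is Hermitian and has a sparse representation of weight $\lambda$. There is a constant $C_2$ such that, with $\delta=(qN2^b)^{C_2}2^{-q}$,
\begin{align}
\big\|U(T+B)U^*-H\big\|&\le\delta,\label{eq:normal1}\\
\big\|\ad_T^jB\big\|&\le C\lambda\eta^j+\delta,\qquad0\le j\le r.\label{eq:normal2}
\end{align}
\end{theo}

\begin{proof}
The $B_l$ are Hermitian, so $U(g)$ is unitary. The representation of $B$ is obtained by drawing $l$ with probability $2^{-l}$.

Let $Q(g)=\sum_{l=0}^qg^lQ_l$, and define polynomials $E_1,E_2$ by
\begin{equation}\label{eq:defect}
\begin{split}
\vartheta Q(g)-\frac i\eta[B(g),Q(g)]&=gE_1(g),\\
(\vartheta+\mathcal D)B(g)-gf'(g)Q(g)&=gE_2(g).
\end{split}
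\end{equation}
By \eqref{eq:flow}, all terms of degree at most $q$ cancel on the left. Therefore
\[
gE_1(g)=-\frac i\eta\sum_{\substack{1\le j,l\le q\\ j+l>q}}g^{j+l}[B_j,Q_l],
\]
and $-gE_2(g)$ is the part of $gf'(g)Q(g)$ of degree greater than $q$. The latter involves only the $Q_l$ with $l\ge q-r$. By Lemma~\ref{lem:series}, both polynomials have negligible coefficients, and their degrees are $\cO(q)$.

From \eqref{eq:U} and \eqref{eq:defect} we get
\begin{align*}
\frac d{dg}\,U(g)Q(g)U(g)^*&=U(g)E_1(g)U(g)^*,\\
\frac d{dg}\,U(g)\big(T+B(g)\big)U(g)^*&=U(g)\big(f'(g)Q(g)+E_2(g)\big)U(g)^*.
\end{align*}
The first equation shows that $U(g)Q(g)U(g)^*-V$ is negligible, uniformly for $g\in[0,1]$. The right-hand side of the second is therefore $f'(g)V$ plus a negligible term. Integrating over $[0,1]$ proves \eqref{eq:normal1}.

For \eqref{eq:normal2}, apply the identity
\[
\mathcal D^j-(-\vartheta)^j=\sum_{k=0}^{j-1}\mathcal D^{j-1-k}(-\vartheta)^k(\mathcal D+\vartheta)
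\]
to $B(g)$, insert \eqref{eq:defect}, and set $g=1$. The term $gf'(g)Q(g)$ does not contribute, since it vanishes to order $r$ at $g=1$ and $k<r$. The term $gE_2(g)$ contributes a negligible amount. Hence $\mathcal D^jB$ differs negligibly from $\sum_{l\le q}(-l)^jB_l$, whose norm is at most $\lambda\sum_ll^j2^{-l}\lesssim\lambda$. Multiplying by $\eta^j$ finishes the proof.
\end{proof}

\begin{rem}
The power $N^3$ in $\lambda$ cannot be lowered on the full tensor product. Clamp $N/2$ unit charges at the origin, and let $N/2$ particles of charge $-1$ and mass $1$ move. A product of hydrogenic orbitals has energy at most $-cN^3$, so the lowest eigenvalue of $H$ is at most $-cN^3/2$ once $L$ and $K$ are large. As $T\ge0$, the estimate \eqref{eq:normal1} then forces $\|B\|\ge cN^3/2-\delta$.
\end{rem}

\subsection{Trotter convergence in operator norm}
A \emph{splitting of order $r$} is a finite product
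\[
S(\tau)=\prod_je^{-ic_j\tau T}e^{-ic_j'\tau B}
\]
with fixed real coefficients that agrees with $e^{-i\tau(T+B)}$ up to order $\tau^{r}$ for all matrices $T,B$. By \cite[Thm.~6]{C+21}, for Hermitian $T$ and $B$,
\begin{equation}\label{eq:commscaling}
\big\|S(\tau)-e^{-i\tau(T+B)}\big\|\le C\tau^{r+1}\sum_{A_0,\dots,A_r\in\{T,B\}}\big\|[A_r,\dots,[A_1,A_0]\dots]\big\|,\qquad\tau\ge0,
\end{equation}
where $C$ depends only on the scheme.

\begin{corr}\label{cor:trotter}
Let $S$ be a splitting of order $r\ge1$, and let $U,B,\lambda,\delta$ be as in Theorem~\ref{thm:normal}, with $\delta\le1$. Then for all $t\ge0$ and $n\ge1$,
\[
\big\|US(t/n)^nU^*-e^{-itH}\big\|\le C\,\frac{(\lambda t)^{r+1}}{n^r}+t\delta .
\]
\end{corr}

\begin{proof}
By the Leibniz rule, each commutator in \eqref{eq:commscaling} is a signed sum of boundedly many products $\prod_k\ad_T^{j_k}B$ with $\sum_k(j_k+1)=r+1$. By \eqref{eq:normal2} and $\eta\le\lambda$, these are $\cO(\lambda^{r+1})$. Adding the errors of the $n$ steps bounds $S(t/n)^n-e^{-it(T+B)}$ by the first term. The second comes from \eqref{eq:normal1} and Duhamel's formula.
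\end{proof}

\section{Quantum circuits for the plane-wave Hamiltonian}\label{sec:circuits}

We count one- and two-qubit gates. A circuit $\mathcal C$ \emph{implements} a unitary $W$ up to error $\eps$ if
\[
\big\|\mathcal C(\phi\otimes\ket0)-(W\phi)\otimes\ket0\big\|\le\eps\|\phi\|\qquad\text{for all }\phi,
\]
where $\ket0$ is the initial state of the work qubits. Such errors add under composition, and $\mathcal C^{-1}$ implements $W^*$ with the same error. A \emph{block encoding} of a contraction $A$ is a unitary $O$ on the system and some ancilla qubits with $(I\otimes\langle0|)\,O\,(I\otimes\ket0)=A$.

To go beyond any fixed order, we replace the Trotter splitting of $T+B$ by a truncated Dyson series. We use the following known result.

\begin{prop}[{Low and Wiebe \cite[Sec.~III]{LW18}, see also \cite{KSB19}}]\label{prop:dyson}
Let $A(s)$, $0\le s\le t$, be a $C^1$ family of Hermitian matrices with $\|A(s)\|\le\alpha$ and $\|A'(s)\|\le\alpha'$. Let $0<\eps<1/2$ and $\ell=\log_2((1+\alpha t+\alpha't^2)/\eps)$. Suppose that a unitary $O$, given a time $s$ from a uniform grid of $2^{\cO(\ell)}$ points in a control register, block encodes $A(s)/\alpha$ with $c$ ancilla qubits. Then the propagator of $i\partial_s\phi=A(s)\phi$ from $0$ to $t$ can be implemented up to error $\eps$ with $\cO((1+\alpha t)\ell)$ controlled calls to $O$ and $O^*$. This needs $(c+\ell)^{\cO(1)}$ further qubits, and as many further gates per call.
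\end{prop}

In \cite{LW18} the error is measured after projecting the ancillas onto $\ket0$. An error $\eps^2/2$ in that sense gives an error $\eps$ in ours, so the cost is the same up to a constant. The required block encodings come from a standard construction.

\begin{lemm}\label{lem:block}
If $A$ has a sparse representation of weight $\alpha$, then $A/\alpha$ has a block encoding with $q^{\cO(1)}$ ancilla qubits that can be implemented up to error $2^{-q}$ with $Nq^{\cO(1)}$ gates and work qubits.
\end{lemm}

\begin{proof}
The ancillas are the string $y$ and two qubits. Controlled on $y$, do the following. Apply to the first qubit the unitary
\[
\begin{pmatrix}x&-\sqrt{1-|x|^2}\\ \sqrt{1-|x|^2}&\bar x\end{pmatrix},\qquad x=x_y(p),
\]
with $x=0$ if $\varphi_y(p)$ is undefined. Apply to the second qubit and the system the involution that exchanges $(0,p)$ with $(1,\varphi_y(p))$ and fixes all other points. Then flip the second qubit. The block in which both qubits are $\ket0$ equals $X_y$. Conjugating by Hadamard gates on $y$ turns this block into $\mathbb E_yX_y=A/\alpha$.

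The involution has a Boolean circuit of size $Nq^{\cO(1)}$. We apply it in place by computing the image in a fresh register, erasing the input with the same circuit, and swapping the registers. For the rotation, we compute its angles to $\cO(q)$ digits, apply controlled rotations, and uncompute.
\end{proof}

\begin{theo}[Polylogarithmic cost in the basis size]\label{thm:planewave}
Let $H$ be the plane-wave Hamiltonian \eqref{eq:TV}, with any $L\ge1$ and $b\ge1$. Let $t\ge0$, $0<\eps<1/2$ and $\Lambda=b+\log_2(N(1+t)/\eps)$. Then $e^{-itH}$ is implemented up to error $\eps$ by an explicit circuit with
\[
(N^2+N^4t)\,\Lambda^{\cO(1)}
\]
gates on $N\Lambda^{\cO(1)}$ qubits.
\end{theo}

\begin{proof}
Apply Theorem~\ref{thm:normal} with $r=0$ and $q=\lceil C_3\Lambda\rceil$. If $C_3$ is large, then $t\delta\le\eps/5$. Thus $e^{-itH}$ is within $\eps/5$ of
\[
U\cdot e^{-itT}\cdot\big(e^{itT}e^{-it(T+B)}\big)\cdot U^*.
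\]
We implement the factors separately.

The free evolution $e^{-isT}$, $|s|\le t$, is a product of $N_0$ explicit one-particle phases. It costs $Nq^{\cO(1)}$ gates at error $2^{-q}$, also when $s$ is read from a register of $\cO(q)$ qubits.

The factor in parentheses is the propagator of $A(s)=e^{isT}Be^{-isT}$. Conjugating the block encoding of $B/\lambda$ from Lemma~\ref{lem:block} by the free evolution gives one of $A(s)/\lambda$. Since $\|A'(s)\|\le2\|T\|\lambda$, Proposition~\ref{prop:dyson} applies with $\ell=\cO(q)$. It needs $\cO((1+\lambda t)q)$ calls for error $\eps/5$.

By \eqref{eq:U}, $U^*$ is the propagator over $0\le g\le1$ of
\[
A(g)=-\frac1\eta\sum_{l=1}^qg^{l-1}B_l.
\]
This family has sparse representations of weight $\lambda/\eta=N$, and $\|A'(g)\|\le qN$. So $U^*$ needs $\cO(Nq)$ calls for error $\eps/5$, and the inverse circuit implements $U$.

In total there are $\cO((N+\lambda t)q)$ calls, each costing $Nq^{\cO(1)}$ gates. Implementing the calls and the free evolutions adds an error $\cO((N+\lambda t)q2^{-q})$, which is at most $\eps/5$ for large $C_3$. The work qubits are reused. As $\lambda=C_1N^3q^6$, the claim follows.
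\end{proof}

\begin{rem}
The form of the potential was used only in Lemma~\ref{lem:shell}, through the bound $C\kappa/|\nu|^2$ on the matrix entries and their computability. Theorems~\ref{thm:normal} and~\ref{thm:planewave} therefore also hold for Yukawa potentials and for spherically truncated Coulomb kernels.
\end{rem}

\section{Molecular dynamics in the continuum}\label{sec:continuum}

We return to the operator $\bH$ in \eqref{eq:H}. Wave functions are stored through the isometry
\[
J:\ell^2(G)\to L^2(\R^{3N_0}),\qquad(J\ket p)(x)=L^{-3N_0/2}e^{i\kappa p\cdot x}\,\mathbf 1_{[-L/2,L/2)^{3N_0}}(x).
\]
Finitely many qubits can only describe states that are approximately confined in phase space. This is our only assumption on the initial state.

\begin{defi}
Let $\rho\ge1$. A unit vector $\psi\in L^2(\R^{3N_0})$ is $(\rho,\eps)$-localized if
\[
\|\mathbf 1_{|x|>\rho}\,\psi\|\le\eps\qquad\text{and}\qquad\|\mathbf 1_{|\xi|>\rho}\,\hat\psi\|\le\eps,
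\]
where $\hat\psi$ is the unitary Fourier transform.
\end{defi}

For example, suppose that for some $\sigma>0$ and $A\ge1$,
\begin{equation}\label{eq:moments}
\||x|^\sigma\psi\|\le A,\qquad\||\xi|^\sigma\hat\psi\|\le A.
\end{equation}
Then $\psi$ is $(\rho,\eps)$-localized with $\rho=(A/\eps)^{1/\sigma}$ for every $\eps\le1$.

\subsection{The discretization error}
Sharper estimates under stronger assumptions are proved in \cite{BTSB26}. For us, any polynomial rate is enough.

\begin{prop}\label{prop:disc}
Let $\psi$ be $(\rho,\eps)$-localized, and assume $|R_j|\le\rho$, $L\ge4\rho$ and $K\ge1$. Then for all $t\ge0$,
\[
\big\|e^{-it\bH}\psi-Je^{-itH}J^*\psi\big\|\le4\eps+CN^6\rho^2(1+t)\Big(\frac1L+\frac1K\Big).
\]
\end{prop}

\begin{proof}
Fix a smooth $\chi:[0,\infty)\to[0,1]$ that equals $1$ on $[0,1]$ and $0$ on $[2,\infty)$.

\emph{Step 1: Regularization.}
Put $\phi=\chi(\sqrt{-\Delta}/\rho)\,\mathbf 1_{|x|\le\rho}\psi$. Then
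\[
\|\psi-\phi\|\le2\eps,\qquad\|\phi\|\le1,\qquad\|\Delta\phi\|\le4\rho^2,\qquad\||x|\phi\|\lesssim\rho.
\]
Replacing $\psi$ by $\phi$ accounts for the term $4\eps$. Write $\phi_s=e^{-is\bH}\phi$. Hardy's inequality gives
\[
\|\bV u\|\lesssim N^2\|\nabla u\|\le N^2\|\Delta u\|^{1/2}\|u\|^{1/2},
\]
and hence $\|\Delta u\|\lesssim\|\bH u\|+N^4\|u\|$. Since $\|\bH\phi_s\|$ is conserved,
\begin{equation}\label{eq:apriori}
\|\Delta\phi_s\|\lesssim N^4\rho^2,\qquad\|\nabla\phi_s\|\lesssim N^2\rho,\qquad\||x|\phi_s\|\lesssim N^2\rho\,(1+s).
\end{equation}
For the last bound, take $F=\min\{|x|,M\}$. Integration by parts gives $\frac d{ds}\|F\phi_s\|^2\le2\|F\phi_s\|\|\nabla\phi_s\|$, and we integrate and let $M\to\infty$.

\emph{Step 2: The periodic potential.}
Consider
\[
v_L(y)=\frac\kappa{2\pi^2}\sum_{\nu\in\Z^3\setminus\{0\}}\frac{e^{i\kappa\nu\cdot y}}{|\nu|^2}=L^{-1}v_1(y/L).
\]
We have $-\Delta v_1=4\pi(\delta_0-1)$ on $(-1,1)^3$, so $v_1-|y|^{-1}$ is smooth there. Hence
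\begin{equation}\label{eq:kernel}
\big|v_L(y)-|y|^{-1}\big|\lesssim L^{-1}\qquad\text{for }|y|_\infty\le L/2.
\end{equation}
Let $\bV_L$ be the potential in \eqref{eq:H} with $v_L(y)$ in place of $|y|^{-1}$. Then $V=J^*\bV_LJ$. Regard the box as a torus. By \eqref{eq:kernel} and Hardy's inequality, applied after a cutoff at scale $L$ around each singularity,
\begin{equation}\label{eq:hardy}
\|\bV_Lu\|\lesssim N^2\big(\|\nabla u\|+\|u\|\big)\qquad\text{on the torus}.
\end{equation}

\emph{Step 3: Comparison.}
Let $\chi_L(x)=\chi(8|x|/L)$ and $u_s=\chi_L\phi_s$. This function is supported in $|x|\le L/4$, so it can be regarded as a function on the torus, and $\|\Delta u_s\|\lesssim N^4\rho^2$. The remainder $u_s^\perp=(I-JJ^*)u_s$ contains only frequencies of modulus at least $K$. Thus, on the torus,
\begin{equation}\label{eq:tail}
\|u_s^\perp\|+\|\nabla u_s^\perp\|\lesssim N^4\rho^2/K.
\end{equation}
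The vector $c_s=J^*u_s$ satisfies
\[
(i\partial_s-H)c_s=J^*\Big(-[\bT,\chi_L]\phi_s+(\bV-\bV_L)u_s+\bV_Lu_s^\perp\Big).
\]
The first term is $\cO(N^2\rho/L)$ by \eqref{eq:apriori}. The second is $\cO(N^2/L)$ by \eqref{eq:kernel}, since $|x_i-x_j|\le L/2$ on the support of $u_s$. The third is $\cO(N^6\rho^2/K)$ by \eqref{eq:hardy} and \eqref{eq:tail}. Duhamel's formula gives
\[
\|c_t-e^{-itH}c_0\|\lesssim N^6\rho^2t\,(L^{-1}+K^{-1}).
\]
Finally,
\[
\|\phi_s-Jc_s\|\le\frac8L\||x|\phi_s\|+\|u_s^\perp\|\lesssim N^4\rho^2(1+s)(L^{-1}+K^{-1}).
\]
We use this at $s=t$, and at $s=0$, where it also bounds $\|J^*\phi-c_0\|$. The claim follows.
\end{proof}

\subsection{Exponentially precise simulation}
We can now prove our main result.

\begin{theo}\label{thm:continuum}
Let $\bH$ be the molecular Hamiltonian \eqref{eq:H}. Let $t\ge0$, $0<\eps<1/2$ and $\rho\ge\max\{1,\max_j|R_j|\}$, and put
\[
\Lambda=\log_2\big(N\rho(1+t)/\eps\big).
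\]
There are $L\ge1$, $b=\cO(\Lambda)$ and an explicit circuit $\mathcal C$ with $(N^2+N^4t)\Lambda^{\cO(1)}$ gates on $N\Lambda^{\cO(1)}$ qubits such that
\[
\big\|(J\otimes I)\,\mathcal C\big(J^*\psi\otimes\ket0\big)-e^{-it\bH}\psi\otimes\ket0\big\|\le6\eps
\]
for every $(\rho,\eps)$-localized state $\psi$.
\end{theo}

\begin{proof}
Take $L=CN^6\rho^2(1+t)/\eps$ and $b=\lceil2\log_2L\rceil$, so that $K\ge L$. For large $C$, the error in Proposition~\ref{prop:disc} is at most $5\eps$. Let $\mathcal C$ be the circuit from Theorem~\ref{thm:planewave}.
\end{proof}

The case $t=0$ of Proposition~\ref{prop:disc} shows that $\|J^*\psi\|\ge1-5\eps$, so normalizing the input changes the error only by $\cO(\eps)$. As usual in Hamiltonian simulation, the preparation of the input is not part of the gate count.

\subsection{Applications}
The first application is that the corrected Trotter splitting keeps its order in the continuum, up to logarithms, even for very rough data.

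\begin{corr}
Let $S$ be a splitting of order $r\ge1$, let $t\ge0$, and let the unit vector $\psi$ satisfy \eqref{eq:moments} for some $\sigma>0$. For each $n\ge3$ one can choose $L$, $b$ and $q=\cO(\log n)$ such that
\[
\big\|JUS(t/n)^nU^*J^*\psi-e^{-it\bH}\psi\big\|=\cO\big(n^{-r}\log^{6(r+1)}n\big).
\]
Here the constants depend on $\bH$, $S$, $t$, $\sigma$ and $A$.
\end{corr}

\begin{proof}
Put $\eps=n^{-r}$. Then $\psi$ is $(\rho,\eps)$-localized with $\log\rho=\cO(\log n)$. Choose $L$ and $b$ as in the proof of Theorem~\ref{thm:continuum}, and $q=\cO(\log n)$ so large that $\delta\le\eps$. Now combine Proposition~\ref{prop:disc} with Corollary~\ref{cor:trotter}, using $\lambda=C_1N^3q^6$.
\end{proof}

The second is that phase estimation keeps its $1/\eps$ scaling, up to logarithms, in the limit of a complete basis.

\begin{corr}
Let $\bH\psi=E\psi$ with $\|\psi\|=1$. Assume that $|E|$, $\||x|\psi\|$ and all $|R_j|$ are at most $A$, where $A\ge1$, and let $0<\eps<1/2$. For suitable $L$ and $b$, given one copy of the normalized state $J^*\psi$, the energy $E$ can be determined to additive error $\eps$ with probability at least $2/3$ using
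\[
N^4\eps^{-1}\log^{\cO(1)}(NA/\eps)
\]
gates.
\end{corr}

\begin{proof}
Standard phase estimation uses controlled evolutions for the times $t_j=2^j/A\le C/\eps$, $j\ge0$. There are $\cO(\log(A/\eps))$ of them, and $\sum_jt_j=\cO(1/\eps)$. If each evolution multiplies the input by $e^{-it_jE}$, the procedure succeeds with probability at least $3/4$.

As in the proof of Proposition~\ref{prop:disc}, $\|\Delta\psi\|\lesssim A+N^4$. Hence $\psi$ is $(\rho,\eps')$-localized for $\eps'=c\eps/A$ and some $\rho\ge A$ that is polynomial in $NA/\eps'$. Choose $L$ and $b$ as in Theorem~\ref{thm:continuum} for the largest time and the error $\eps'$. By Proposition~\ref{prop:disc}, the circuit of Theorem~\ref{thm:planewave} for time $t_j$ and error $\eps'$ multiplies $J^*\psi$ by $e^{-it_jE}$ up to an error $\cO(\eps')$. For a small constant $c$, these errors lower the success probability by less than $1/12$. Adding a control costs a constant factor, and summing the gate counts over $j$ gives the claim.
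\end{proof}

\end{document}
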